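\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[paper=a4paper]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\e}{\varepsilon}
\newcommand{\fr}{\partial}
\newcommand{\inv}{^{-1}}
\newcommand{\Fin}{F^{\mathrm{in}}}
\newcommand{\Fout}{F^{\mathrm{out}}}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{conjecture}[prop]{Conjecture}
\newtheorem*{mainthm}{Main Theorem}

\begin{document}

\title[Queer quasi-solenoids]{Hyperbolic polynomial automorphisms of $\C^2$ with queer quasi-solenoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

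\begin{abstract}
We construct dissipative hyperbolic H\'enon maps which have no attracting cycle, although their Julia set contains a non-constant path. This disproves a conjecture of Dujardin and shows that the queer quasi-solenoids of Dujardin and Lyubich exist. We also extend the Dujardin--Lyubich classification of Julia components from $|\jac f|<1/d$ to $|\jac f|<d^{-\kappa}$, where $d$ is the degree and $\kappa<1/2$ is Littlewood's exponent. The examples lie in this larger range, so the hypothesis on stable holonomy cannot be removed from the extended theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preamble on hyperbolic H\'enon maps}
Let $f$ be a polynomial automorphism of $\C^2$ of dynamical degree $d\geq2$. Denote by $K$ the set of points with bounded two-sided orbit and by $J\subset K$ the Julia set. Following Bedford and Smillie \cite{bs1}, $f$ is called \emph{hyperbolic} when $J$ is a hyperbolic set. The non-wandering set then consists of $J$ and finitely many periodic orbits.

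Dujardin and Lyubich \cite{DL} described the connected components of $J$ when $f$ is hyperbolic, $J$ is disconnected and $|\jac f|<1/d$. Every non-trivial component is attracted by one of finitely many periodic \emph{quasi-solenoids}. These are components with local product structure, whose stable slices are totally disconnected and whose unstable slices are locally connected and unbounded in their leaves. A quasi-solenoid is \emph{queer} if its component in $K$ contains no attracting periodic point. Whether queer components exist was left open in \cite{DL}.

\subsection{One-dimensional prototype}
For a hyperbolic polynomial in one variable, every non-trivial periodic component of the filled Julia set contains an attracting point. In particular the Julia set is totally disconnected when there is no attracting cycle. In two variables, Dujardin \cite{connex} proved that a dissipative hyperbolic map with connected Julia set has an attracting cycle, and proposed the following (see also \cite[Conj. 1.2]{DL}).

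\begin{conjecture}\label{conj}
If a dissipative hyperbolic polynomial automorphism of $\C^2$ has no attracting cycle, its Julia set is a Cantor set.
\end{conjecture}

In \cite{DL} queer components are excluded, and the conjecture is proved, for $|\jac f|<1/d$ under an extra hypothesis called \emph{Non-Divergence of Holonomy} (NDH). It requires that for $x,y\in J$ on one stable manifold, the germ of stable holonomy from $x$ to $y$ can be continued along every path in $J\cap W^u(x)$ starting at $x$. No map violating NDH was known.

\subsection{Main result}
\emph{Littlewood's exponent} $\kappa$ is the infimum of the numbers $\kappa'$ for which
\begin{equation}\label{eq:littlewood}
\int_\dd\frac{|P'|}{1+|P|^2}\,d\mathrm{Area}\leq C_{\kappa'}\,n^{\kappa'}
\end{equation}
for all $n\geq1$ and all polynomials $P$ of degree at most $n$. Lewis and Wu \cite{LW} proved that $\kappa<1/2$; see \cite{BeS} for more on this constant.

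\begin{mainthm}\
\begin{enumerate}[(A)]
\item Let $f$ be a hyperbolic polynomial automorphism of $\C^2$ of dynamical degree $d$. Assume that $J$ is disconnected and that $|\jac f|<d^{-\kappa}$. Then each of the uncountably many components of $J$ is a point, a continuum bounded in an unstable leaf, or one of finitely many periodic quasi-solenoids. The components of the second kind wander and are attracted by the quasi-solenoids. Each component of $K$ contains exactly one component of $J$. If NDH holds, no component is queer.
\item For every $\e>0$ there are hyperbolic H\'enon maps
$$f(x,y)=(p(x)-by,\,x),\qquad 0<b<d^{-1/2+\e},$$
of arbitrarily large degree $d$, which have no attracting cycle and whose Julia set is disconnected and contains a non-constant path.
\end{enumerate}
\end{mainthm}

Thus \emph{Conjecture \ref{conj} is false}, even for maps with arbitrarily small Jacobian. For $\e<1/2-\kappa$, part (A) applies to the maps of part (B). Therefore these maps \emph{have a queer quasi-solenoid and violate NDH}, and NDH cannot be dropped from (A). The examples have $|\jac f|>1/d$, and we do not decide whether queer components occur in the narrower range of \cite{DL}.

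\subsection{Outline}
The bound on the Jacobian enters \cite{DL} only through the total disconnectedness of stable slices. We derive this property from \eqref{eq:littlewood} in Section \ref{sec:stable}, which proves (A).

The rest of the paper proves (B). Orbits of $f$ are solutions of $x_{n+1}=p(x_n)-bx_{n-1}$. If $x_n$ is a critical point of $p$ with value $v$, then $x_{n+1}=v-bx_{n-1}$, so \emph{the critical value seen by an orbit depends on its past}.

In Section \ref{sec:model} we define a one-dimensional map on a domain with two arms whose tips touch at a critical value $v$. It has an invariant loop, which visits both tips and crosses itself at the critical points. In Section \ref{sec:fingers} we replace the tips by two disjoint ``fingers'' of size $b$, each of which captures a prescribed half of the points $v-bx_{n-1}$. In Section \ref{sec:poly} we approximate the resulting map by a polynomial, taking care that the new values of $v-bx_{n-1}$ miss the fingers. All critical values then escape, so $f$ is hyperbolic and has no sink (Section \ref{sec:hyp}). On the other hand, each time the loop enters a finger it turns around the critical value determined by its own past. For this reason it survives in $K$ (Section \ref{sec:path}).

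\subsection*{Notes}
The use of Hausdorff dimension to disconnect stable slices is attributed to Berger in \cite[Prop. 4.3]{DL}. The range $|\jac f|\leq d^{-1/2}$ is already within reach of Wolf's dimension estimates \cite{wolf}; we need to go beyond it to meet the examples. Eremenko \cite{eremenko} related \eqref{eq:littlewood} to iteration in order to bound $\kappa$ from below. Critical values depending on the past appear in Ishii's non-planar examples \cite{ishii}, and Section \ref{sec:path} is a shadowing argument in the spirit of \cite{IS}. For approximation with control of critical values, compare \cite{BL}.

\section{Preliminaries and notation}

We write $X\lesssim Y$ for $X\leq CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$. The letters $c,C$ denote positive constants which may change from line to line. We use freely the Koebe theorems and the boundary regularity of conformal maps \cite{pommerenke}.

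\subsection{A criterion for hyperbolicity}
For $f(x,y)=(p(x)-by,x)$, the points of $K$ are the pairs $(x_0,x_{-1})$ coming from bounded solutions $(x_n)_{n\in\Z}$ of
\begin{equation}\label{eq:orbit}
p(x_n)=x_{n+1}+bx_{n-1}.
\end{equation}
We call these solutions \emph{bounded orbits}.

\begin{lem}\label{lem:cone}
Let $\rho>0$ be a continuous function on $\C$ and let $\Lambda>1$. Assume that every bounded orbit satisfies
$$|p'(x_0)|\rho(x_1)\geq\Lambda\rho(x_0),\qquad |b|\rho(x_1)\leq\tfrac12(\Lambda-1)\rho(x_{-1}).$$
Then $K$ is a hyperbolic set of saddle type. In particular $K=J$, and $f$ has no attracting cycle.
\end{lem}

\begin{proof}
Multiply the $n$-th term of a solution of the linearization of \eqref{eq:orbit} by $\rho(x_n)$. The result satisfies $u_{n+1}=a_nu_n-b_nu_{n-1}$ with $|a_n|\geq\Lambda$ and $|b_n|\leq(\Lambda-1)/2$. If $|u_n|\geq|u_{n-1}|$, then $|u_{n+1}|\geq\frac{\Lambda+1}2|u_n|$. If $|u_{n+1}|\leq|u_n|$, then $|u_{n-1}|\geq2|u_n|$. This is the cone criterion.
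\end{proof}

\subsection{Long strips}
Let $\mathbb S=\{|\im\zeta|<\pi/2\}$. A \emph{strip coordinate} on a simply connected domain with two marked ends is a conformal map onto $\mathbb S$ sending these ends to $\pm\infty$.

\begin{lem}\label{lem:strip}
Let $\Theta:\mathbb S\cap\{l_1<\re\zeta<l_2\}\to\mathbb S$ be holomorphic, where $l_2=\infty$ is allowed. Assume that $\im(\Theta(\zeta)-\zeta)$ tends to $0$ at the horizontal sides. Then for some $t\in\R$,
$$\Theta(\zeta)=\zeta+t+O\big(e^{l_1-\re\zeta}+e^{\re\zeta-l_2}\big)\quad\text{for } l_1+1\leq\re\zeta\leq l_2-1,$$
and $\Theta'-1$ obeys the same bound. The implied constant is absolute.
\end{lem}

\begin{proof}
The harmonic function $\im(\Theta-\zeta)$ is bounded by $\pi$ and vanishes on the horizontal sides. Its Fourier expansion in $\im\zeta$ gives the bound on $\Theta'-1$. Integrate from the middle of the rectangle, or from $+\infty$.
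\end{proof}

\section{Stable total disconnectedness}\label{sec:stable}

\begin{prop}\label{prop:stable}
If $f$ is hyperbolic and $|\jac f|<d^{-\kappa}$, then $J\cap W^s(x)$ has zero length, hence is totally disconnected, for every $x\in J$.
\end{prop}

\begin{proof}
Fix $\kappa'>\kappa$ with $|\jac f|\,d^{\kappa'}<1$. For $z\in J$ let $\lambda^{u/s}_n(z)=\|df^n|_{E^{u/s}(z)}\|$, so that $\lambda^u_n\lambda^s_n\asymp|\jac f|^n$. Fix a small $\delta>0$ and let $S_n\subset J$ be a maximal $(n,\delta)$-separated set.

Choose finitely many small affine disks $\Delta_i$, centered on $J$ and tangent to $E^u$ at their centers, such that for every $z\in J$, $W^s_{\delta/10}(z)$ crosses the inner half of some $\Delta_i$. Let $B_z\subset\Delta_i$ be the disk of radius $c/\lambda_n^u(z)$ about the crossing point. If $c$ is small, the graph transform and bounded distortion show that the points of $B_z$ stay $\delta/3$-close to the orbit of $z$ up to time $n$, and that $\|(f^n|_{\Delta_i})'\|\asymp\lambda^u_n(z)$ on $B_z$. In particular, in each $\Delta_i$ the disks $B_z$, $z\in S_n$, are disjoint. The two coordinates of $f^n|_{\Delta_i}$ are polynomials of degree $O(d^n)$, and they are uniformly bounded on these disks. So \eqref{eq:littlewood} gives
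$$\sum_{z\in S_n}\frac1{\lambda^u_n(z)}\asymp\sum_{z\in S_n}\int_{B_z}\|(f^n|_{\Delta_i})'\|\,d\mathrm{Area}\lesssim d^{\kappa'n}.$$

If $y\in J\cap W^s_\delta(x)$, then $f^{-n}(y)$ stays $\delta$-close to the orbit of some $z\in S_n$ up to time $n$. By bounded distortion, the points $y$ corresponding to a given $z$ form a set of diameter $O(\lambda^s_n(z))$. The sum of these diameters is $O(|\jac f|^nd^{\kappa'n})$, which tends to $0$. Thus local stable slices have zero length, and $J\cap W^s(x)$ is a countable union of preimages of such slices.
\end{proof}

Sections 5 and 6 and Theorem 8.4 of \cite{DL} establish all the conclusions of (A) for any dissipative hyperbolic map whose Julia set is disconnected and has totally disconnected stable slices (see in particular Theorem 6.4 and Proposition 6.6 there). So part (A) follows from Proposition \ref{prop:stable}.

\section{A pinched one-dimensional model}\label{sec:model}

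Fix an integer $k\geq10$ and set
$$N=2k+14,\qquad \psi=\frac1{10N},\qquad \alpha=1-\frac1{2k},\qquad \nu=\frac{2\pi}{M\psi},$$
where the integer $M$ is so large that $\nu\leq1/(8k)$. Note that $3/4<\alpha<1-2\nu$.

\subsection{The map}
Let $T$ be the polynomial of degree $8$ defined by
$$T(\sin u)=\tfrac12-\tfrac16\cos8u.$$
Its critical values are $w=1/3$ and $v=2/3$, and $T\inv(v)$ consists of four simple critical points. Among its eight simple zeros are two real ones $\pm a$, with $a>0$, and one, $\beta$, on the positive imaginary axis.

The petal $D=\{|z^M-1|<1,\ |\arg z|<\pi/(2M)\}$ is convex, contains $(0,1]$ and lies in $\dd(0,2)$. Its preimage $D'=T\inv(D)$ is a Jordan domain. Enlarge $D'$ to a Jordan domain $V$, symmetric about the imaginary axis and smoothly bounded except for corners at $\beta$ and $\pm a$, such that:
\begin{itemize}
\item $V$ coincides with $D'$ near $\beta$;
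\item near $\pm a$, $V$ is the preimage under $T$ of the wider sector $\{|\arg z|<\pi/M\}$;
\item the five other zeros of $T$ lie in $V$;
\item the arc of $\fr V$ from $a$ to $\beta$ contains a point where $|T|=4$.
\end{itemize}

Next take a small $\delta>0$. Attach to $\delta D$ two conjugate arms, running inside $D$ above and below the real axis and ending at $v$. This gives a simply connected domain $U$ with $\overline U\subset D\cup\{0\}$ and $\overline U\cap[w,\infty)=\{v\}$. We require that:
\begin{itemize}
\item $U$ coincides with $\delta D$ near $0$, and $\fr U$ is smooth except at $0$ and $v$;
\item near $v$, $U$ is the union of the two vertical sectors $\{|\arg(\mp i(x-v))|<\psi/2\}$;
\item the boundary of the bounded component $W\ni w$ of $\C\setminus\overline U$ contains $\delta\Gamma$, where $\Gamma$ is a fixed arc of $\fr D$ around the point $2^{1/M}$.
\end{itemize}
Let $\widehat U$ be $\overline U$ with $v$ split into an upper tip $v_+$ and a lower tip $v_-$. Let $\iota:\overline V\to\widehat U$ be the Riemann map with $\iota(\beta)=0$ and $\iota(\pm a)=v_\pm$. It satisfies $\iota(-\bar z)=\overline{\iota(z)}$. Our model is
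$$g=T\circ\iota\inv.$$
It sends $0$ and $v_\pm$ to $0$. Near $v$ we have $|g|\asymp|x-v|^\nu$ and $|g'|\asymp|x-v|^{\nu-1}$. The set $\cC=g\inv(v)\subset U$ consists of four simple critical points.

\begin{lem}
The map $g$ extends holomorphically to $0$. If $\delta$ is small, then $\lambda:=g'(0)>1$.
\end{lem}

\begin{proof}
Reflection in the variable $x^M$ gives $g(x)=\lambda x(1+O(x^M))$ with $\lambda>0$. Let $H(x)$ be the harmonic measure of $\fr W$ in $U$ seen from $x$. Then $H\circ\iota$ does not depend on $U$, so $H(x)\sim c_1(\lambda x)^M$ as $x\to0^+$, with $c_1$ independent of $\delta$. By the maximum principle, $H(x)$ is at least the harmonic measure of $\delta\Gamma$ in $\delta D$, which is asymptotic to $c_2(x/\delta)^M$. Hence $\lambda\geq c/\delta$.
\end{proof}

Fix such a $\delta$. Let $\chi$ be the Koenigs map at $0$, with $\chi(0)=0$, $\chi'(0)=1$ and $g(\chi(z))=\chi(\lambda z)$. It is real.

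Let $\rho_\Omega$ be the density of the hyperbolic metric of $\Omega=D\setminus\{v,w\}$, extended by $+\infty$ outside $\Omega$. For a large constant $B$, put
$$\rho(x)=\min\big(\rho_\Omega(x),\,B|x-v|^{-\alpha}\big).$$

\begin{lem}\label{lem:metric}
If $B$ is large, there is $\Lambda>1$ such that $|g'(x)|\rho(g(x))\geq\Lambda\rho(x)$ whenever $x\in U\cup\{0\}$ and $g(x)\in\overline U\setminus\{v\}$.
\end{lem}

\begin{proof}
Suppose first that $\rho=\rho_\Omega$ at $g(x)$. Then $g(x)$ lies in a compact subset of $\Omega$. Since $g:g\inv(\Omega)\to\Omega$ is a finite covering and $g\inv(\Omega)\subset U\subsetneq\Omega$, the Schwarz lemma gives the result.

Otherwise, for large $B$, $g(x)$ is close to $v$ or to $0$. If it is close to $v$, then $x$ is close to $\cC$, and the expansion factor is $\gtrsim\dist(x,\cC)^{1-2\alpha}$, which is large. If it is close to $0$, there are three cases. For $x$ near $0$ the factor is close to $\lambda$. For $x$ near $v$ it is $\gtrsim|x-v|^{\nu-1+\alpha}$, which is large. Near the five remaining zeros of $g$, $\rho_\Omega$ is bounded and the factor is $\gtrsim B$.
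\end{proof}

\subsection{The invariant loop}
The function $\frac12-\frac16\cos8u$ maps $\{|\re u|<\pi/8,\ \im u>0\}$ conformally onto $\C\setminus[w,\infty)$. Let $u(x)$ be its inverse. Then $\re u$ has the sign of $\im x$, and $u(v_\pm)=\pm\pi/8$. The eight inverse branches of $T$, and those of $g$ on $\overline D\setminus[w,\infty)$, are
$$t_m(x)=\sin\big(m\pi/4+(-1)^mu(x)\big),\qquad h_m=\iota\circ t_m,\qquad m\in\Z/8\Z.$$
They satisfy $h_0(0)=0$, $h_{\pm2}(0)=v_\pm$ and
\begin{equation}\label{eq:match}
h_m(v_+)=h_{m+1}(v_+)\ \text{ for even }m,\qquad h_m(v_-)=h_{m+1}(v_-)\ \text{ for odd }m.
\end{equation}
Put $\tau_m=(2m+1)/16$ and $I_m=[\tau_{m-1},\tau_m]$. Note that $4\tau_m\equiv(-1)^m/4$ modulo $1$.

\begin{lem}\label{lem:loop}
There is a continuous loop $\gamma:\R/\Z\to\widehat U$ with $\gamma(\tau)=h_m(\gamma(4\tau))$ on $I_m$ and $\gamma(-\tau)=\overline{\gamma(\tau)}$. Moreover:
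\begin{enumerate}[(a)]
\item $\gamma\inv(0)=\{0\}$ and $\gamma\inv(v_\pm)=\{\pm1/4\}$;
\item there are $\theta,\sigma>0$ such that $\arg\gamma(t)\geq\theta$ for small $t>0$, and $|\gamma(\pm\frac14+t)-v|\asymp|t|^\sigma$ for small $|t|$;
\item the sets $Y_\pm=\{\gamma(\tau):16\tau\equiv\pm1/4\}$ have $16$ points each and form a partition of $g\inv(\cC)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\alpha<1$, the path metric of $\rho$ on $\widehat U$ is complete and induces the usual topology. The $h_m$ contract it by Lemma \ref{lem:metric}. Consider the loops with $\gamma(0)=0$ and $\gamma(\pm1/4)=v_\pm$. By \eqref{eq:match}, replacing $\gamma$ by $h_m(\gamma(4\tau))$ on $I_m$ preserves this class. This operation is a contraction, and $\gamma$ is its fixed point. The symmetry follows from uniqueness.

If $\gamma(\tau)=0$, then $\tau\in I_0$ and $\gamma(4\tau)=0$, so by induction $\tau=0$. If $\gamma(\tau)=v_\pm$, then $\tau\in I_{\pm2}$ and $\gamma(4\tau)=0$. This proves (a).

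The branches $t_1,t_2$ have positive real part, and so has $t_0$ on the upper half-plane. Hence $\im\gamma>0$ on $[1/16,1/4)$, and then on $(0,1/4)$ by induction. Near $0$ we have $\chi\inv(\gamma(4t))=\lambda\chi\inv(\gamma(t))$. This gives $\theta$, and also $|\gamma(t)|\asymp|t|^{\log_4\lambda}$. Applying $h_{\pm2}$ we get (b), with $\sigma=\nu\inv\log_4\lambda$.

Finally, $\gamma(\tau_j)=\iota(\sin2\pi\tau_j)$, and $\sin2\pi t$ is injective on each interval $4I_m$. So the four parameters $\tau\in I_m$ with $16\tau\equiv\pm1/4$ give the four points of $h_m(\cC)$. The eight sets $h_m(\cC)$ are disjoint, and (c) follows.
\end{proof}

\section{Opening the pinch}\label{sec:fingers}

\subsection{The fingers}\label{subs:fingers}
We shall modify $U$ near $v$ in the coordinate $\xi=(v-x)/b$. The critical value $v-by$ has coordinate $\xi=y$, so we draw the fingers in the same plane as the model.

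Choose points $\xi_\pm\in U$ with $3<|g(\xi_\pm)|<5$, close to the outer boundary of $U$, with $\xi_+$ below the real axis and $\xi_-$ above it. Join them to infinity by disjoint polygonal rays $L_\pm$ which cross $\fr U$ only once, avoid $\iota(\overline{D'})$, and end along the axes of the sectors $\Sigma_\pm=\{|\arg(\pm i\xi)|<\psi/2\}$. Let $u_\pm$ be their initial unit directions.

Choose a closed polygonal Jordan domain $E_0\subset U$ which contains $Y_+\cup Y_-$ in its interior and meets $L_\pm$ only at $\xi_\pm$. We require that near $\xi_\pm$ its complement is the sector of angle $\pi/N$ bisected by $L_\pm$. We call these two sectors the \emph{notches}.

Draw two disjoint smooth arcs in $E_0$, starting at $\xi_\pm$ and passing through $Y_\pm$. Approximation with interpolation gives polynomials $\varphi_\pm$, univalent near $[0,17]$ and with disjoint images there, such that
$$\varphi_\pm(0)=\xi_\pm,\quad \varphi_\pm'(0)=-u_\pm,\quad \varphi_\pm((0,17])\subset\operatorname{Int}E_0,\quad \varphi_\pm(\{1,\dots,16\})=Y_\pm.$$
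For small $\varpi>0$, the \emph{inner finger} is the image of a thin hexagon:
$$\Fin_\pm=\varphi_\pm\big(\{|\im t|<\varpi/2,\ |\arg t|<\psi/2,\ |\arg(17-t)|<\pi/M\}\big).$$
Put $o_\pm=\varphi_\pm(17)$. Let $\Xi_\pm$ map $\Fin_\pm$ conformally onto $\{|\arg z|<\pi/M\}$, sending $\xi_\pm$, $\varphi_\pm(1)$, $o_\pm$ to $\infty$, $1$, $0$. By the symmetry of the hexagon, $\Xi_\pm>0$ on $Y_\pm$.

We now choose $\varpi$. Under iteration of $h_0$, an interval in $W\cap(0,w)$ stays real and tends to $0$. So there are a small open interval $Z\subset(0,\infty)$ and an integer $n_0$ such that
\begin{equation}\label{eq:Z}
g^j(\chi(Z))\subset U\ \text{ for }0\leq j<n_0,\qquad g^{n_0}(\chi(Z))\subset W.
\end{equation}
Fix $z_0\in Z$. By Lemma \ref{lem:strip}, $\Xi_\pm(\varphi_\pm(j))\sim\exp(-2\pi(j-1)/(M\varpi))$ as $\varpi\to0$, for $1\leq j\leq16$. Take $\varpi$ small with $2\pi/(M\varpi)\in\Z\log\lambda$. Then
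\begin{equation}\label{eq:phase}
z_0\,\Xi_\pm(Y_\pm)\subset\lambda^\Z Z.
\end{equation}

The \emph{outer finger} $\Fout_\pm$ is a thin simply connected neighborhood of $L_\pm\setminus\{\xi_\pm\}$. It coincides with $\Sigma_\pm$ near infinity and with $\varphi_\pm(\{|\arg(-t)|<\psi/2\})$ near $\xi_\pm$, and is smoothly bounded elsewhere. We take the closures of the outer fingers disjoint from each other, from $\iota(\overline{D'})$ and from $E_0\setminus\{\xi_+,\xi_-\}$.

\subsection{The perturbed model}
\emph{All the objects above are now fixed. We let $r\to0$ and put}
$$b=r^k,\qquad \ell(x)=|x-v|+b.$$
Constants may depend on the fixed objects but not on $r$. Note that $b^{1-\alpha}=r^{1/2}$ and $b^{2\nu}\geq r^{1/4}$.

For $\omega_\pm\asymp r^4$, join the two parts of each finger by a narrow neck:
$$F_\pm=\Fout_\pm\cup\varphi_\pm(\dd(0,\omega_\pm))\cup\Fin_\pm.$$
Let $U_b\subset D$ be the Jordan domain obtained from $U$ by replacing, near $v$, the sectors $v-b\Sigma_\pm$ by $v-bF_\pm$. It agrees with $U$ outside $\dd(v,Cb)$. Let $\iota_b:\overline V\to\overline{U_b}$ be the Riemann map with $\iota_b(\beta)=0$ and $\iota_b(\pm a)=v-bo_\pm$. Set $g_b=T\circ\iota_b\inv$.

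\begin{prop}\label{prop:gb}
The numbers $\omega_\pm\asymp r^4$ can be chosen so that the following holds.
\begin{enumerate}[(a)]
\item $\iota_b-\iota=O(b)$ on $\overline V$. Also $g_b-g$ and $g_b'-g'$ are $O(b)$ near $0$ and on compact subsets of $U$.
\item There are $s_\pm\in z_0\lambda^\Z$ with $s_\pm\asymp(br^8)^\nu$ such that $g_b(v-b\xi)/s_\pm\to\Xi_\pm(\xi)$ locally uniformly on $\Fin_\pm$.
\item If $x\in g_b\inv(D)$ is near $v$, then $|g_b'(x)|\gtrsim\ell(x)^{2\nu-1}$.
\item If $g_b(x)\in D$ and $\dist(g_b(x),\fr D)\gtrsim r$, then $\dist(x,\fr U_b)\gtrsim r^4\ell(x)$.
\end{enumerate}
\end{prop}

In particular $r\ll b^{2\nu}\ll s_\pm\ll b^\nu$.

\begin{proof}
Let $\zeta$ be the strip coordinate on $V$ with $\zeta(\pm a)=\pm\infty$ and $\zeta(\beta)=i\pi/2$. Near $\pm a$ we have $T\sim Ce^{\mp2\zeta/M}$. Put $\zeta_0=\zeta\circ\iota\inv$ and $\zeta_b=\zeta\circ\iota_b\inv$. Lemma \ref{lem:strip} applies to $\zeta_b\circ\zeta_0\inv$, which fixes $i\pi/2$. It gives
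$$\zeta_b-\zeta_0=O\big((b/|x-v|)^{\pi/\psi}\big)\quad\text{for }|x-v|\geq Cb,$$
and $\zeta_b-\zeta_0=O(b^{\pi/\psi}|\zeta_0-i\pi/2|)$ near $0$, with the corresponding bounds on derivatives. Since $|dx/d\zeta_0|\asymp|x-v|$ away from $0$, and $\zeta_0-i\pi/2$ is a univalent function of $x^M$ near $0$, we get (a).

Consider the finger $F_+$; the other one is treated in the same way. It is reached through four pieces, each of which is a fixed domain in its own coordinate: the domain $U$, the outer finger, the neck $\{|\arg(\pm t)|<\psi/2\}\cup\dd$ in the coordinate $t=\varphi_+\inv(\xi)/\omega_+$, and the inner finger. By Lemma \ref{lem:strip}, on each piece $\zeta_b$ is a real translate of a fixed strip coordinate, up to $o(1)$. This holds as far as the middle of the long sector shared with the next piece. In these sectors the fixed coordinates have the form $\pm\frac\pi\psi\log(\text{local coordinate})+\mathrm{const}+o(1)$, and the three changes of scale are $b$, $\omega_+$ and $\omega_+$. So on $\Fin_+$, $\zeta_b$ equals a fixed strip coordinate plus $\frac\pi\psi\log\frac1{b\omega_+^2}+o(1)$. Therefore
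$$g_b(v-b\xi)\sim C_+(b\omega_+^2)^\nu\,\Xi_+(\xi).$$
Changing $\omega_+$ by a bounded factor, we get $s_+:=C_+(b\omega_+^2)^\nu\in z_0\lambda^\Z$. This is (b).

If $x\in g_b\inv(D)$ is near $v$, then $|\im\zeta_b(x)|\leq\pi/3$, because at $\pm a$ the angle of $D'$ is half that of $V$. Write $\Delta=\dist(x,\fr U_b)$. By Koebe's theorem, $|g_b'|\asymp|g_b|/\Delta$. The description of $\zeta_b$ gives:
\begin{itemize}
\item $|g_b|\asymp\ell^\nu$ and $\Delta\asymp\ell$ for $|x-v|\geq Cb$;
\item $|g_b|\gtrsim s_\pm$ and $br^4\lesssim\Delta\lesssim b$ in the rest of the finger, away from its end;
\item $|g_b|\asymp s_\pm|\xi-o_\pm|$ and $\Delta\asymp b|\xi-o_\pm|$ near the end.
\end{itemize}
This proves (c), and (d) near $v$. Away from $v$, (d) holds because $g_b$ is uniformly Lipschitz and $g_b(\fr U_b)\cap D=\emptyset$.
\end{proof}

Put $\rho_b=\min(\rho_\Omega,B\ell^{-\alpha})$, so that $\rho_b\asymp\ell^{-\alpha}$ on $\overline D$. For points depending on $r$, write $x\approx x'$ if $|x-x'|\leq O(b)+o(\ell(x))$. This implies $\ell(x)\asymp\ell(x')$.

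\begin{lem}\label{lem:expansion}
Let $x\in g_b\inv(D)$ with $\dist(x,\cC)\geq b^{3/4}$. Let $x^0\approx x$ and $x^1\approx g_b(x)$, with $\dist(x^1,U)\to0$. Then
$$\liminf_{r\to0}\ |g_b'(x)|\,\rho_b(x^1)/\rho_b(x^0)\geq\Lambda.$$
\end{lem}

\begin{proof}
We may assume that $x\to x_*$. If $x_*=v$, the ratio is $\gtrsim\ell(x)^{2\nu-1+\alpha}\to\infty$ by Proposition \ref{prop:gb}(c). If $x_*\in\cC$, put $t=|x-x_*|\geq b^{3/4}$. Then $|g_b'(x)|\asymp t$ and $\ell(x^1)\asymp t^2+b$, so the ratio is $\asymp t(t^2+b)^{-\alpha}\to\infty$. In all other cases the ratio converges to the one in Lemma \ref{lem:metric}.
\end{proof}

\section{The polynomial}\label{sec:poly}

Let $A(z)=v+(1+r)(z-v)$ and $q=A\circ g_b$. Since $D$ is convex, $A(D)$ contains the $3c_0r$-neighborhood of $D$ for some $c_0>0$. For $j=1,2$, let $D_j$ be the closed $jc_0r$-neighborhood of $D$. Then $E_1=q\inv(D_2)$ is a closed Jordan domain in $U_b$, and it contains $Y_\pm$.

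\subsection{A Green function}
Let $E_0'$ be the image of $E_0$ under the complex affine map sending $\xi_\pm$ to $\xi_\pm-r_\pm u_\pm$, where $r_+=r$ and $r_-\asymp r$ is chosen below. Let $E\subset U_b$ be the continuum $E_1\cup E_0'$ with its holes filled. The outer fingers are connected, unbounded and disjoint from $E_1\cup E_0'$, so they lie outside $E$. Hence, in a fixed neighborhood of $\xi_\pm$, the complement of $E$ is the notch of $E_0'$.

Let $\Phi:\C\setminus E\to\C\setminus\overline\dd$ be the Riemann map fixing $\infty$. Put $G=\log|\Phi|$, extended by $0$ on $E$. Let $z$ be the isometric coordinate in which the notch is $\{|\arg z|<\pi/(2N)\}$. By reflection and Harnack's inequality,
\begin{equation}\label{eq:notch}
\log\Phi=i\theta_\pm+a_\pm z^N(1+O(z^N)),\qquad z(\xi_\pm)=r_\pm(1+O(r)),
\end{equation}
where $\theta_\pm$ is real and $a_\pm\asymp1$ is positive. Green functions of continua of diameter bounded below are uniformly H\"older, so $G$ depends continuously on $r_-$. We can thus choose $r_-\asymp r$ such that
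$$\eta:=G(\xi_+)=G(\xi_-)\asymp r^N.$$

\begin{lem}\label{lem:green}
For small $r$, $\{G\leq4\eta\}\subset U_b$.
\end{lem}

\begin{proof}
In the annulus $Cb<|x-v|<c$, the complement of $\overline{U_b}$ consists of two sectors of angle $\pi-\psi$: an outer one, and an inner one contained in $W$. Put $\mu=\pi/(\pi-\psi)$. By the standard harmonic measure estimate in a sector, $G\gtrsim|x-v|^\mu$ on the axis of the outer sector. The complement of the two closed fingers is connected, so Harnack's inequality in the coordinate $\xi$ gives $G\gtrsim b^\mu$ at the entrance of the inner sector. The same estimate then gives $G\gtrsim b^{2\mu}$ on the axis of this sector. By Harnack's inequality again, $G(x)\gtrsim b^{2\mu}\geq r^{2k+1}$ whenever $\dist(x,U_b)\gtrsim\ell(x)$.

Every $x\in\fr U_b$ is the vertex of a sector of angle $\pi/3$ and radius $c\ell(x)$ disjoint from $U_b$. Moreover $\dist(x,E)\gtrsim r^4\ell(x)$ by Proposition \ref{prop:gb}(d). Descending along this sector, we get $G(x)\gtrsim r^{2k+1}(r^4)^3=r^{N-1}\gg\eta$. The minimum principle outside $U_b$ finishes the proof.
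\end{proof}

\subsection{Approximation}
Let
\begin{equation}\label{eq:degree}
d=\lceil r^{-N-2}\rceil=\lceil r^{-2k-16}\rceil,
\end{equation}
so that $d\eta\asymp r^{-2}$. We call a quantity \emph{negligible} if it is $O(r^j)$ for every $j$; an example is $e^{-d\eta/2}$.

Put $Q=\vartheta\Phi^d$ outside $E$ and $Q=0$ on $E$, where $|\vartheta|=e^{-d\eta}$. Thus $|Q(\xi_\pm)|=1$. Eight arcs of length $2\pi/9$ do not cover the circle, so we may choose $\arg\vartheta$ such that
\begin{equation}\label{eq:arg}
\Big|\arg\frac{x-g(\xi_\pm)}{Q(\xi_\pm)}\Big|\geq\frac\pi9\qquad\text{for all }x\in\cC\text{ and both signs.}
\end{equation}

Let $P_n$ be the Faber polynomials of $E$, that is, the polynomial parts of the $\Phi^n$. For $n\geq1$, Cauchy's formula on $\{|\Phi|=1+1/n\}$ and Koebe's theorem give $|P_n|\lesssim n$ on $E$. Hence $|P_n-\Phi^n|\lesssim n$ outside $E$. The function $q$ is bounded on $U_b$, so by Lemma \ref{lem:green} it has a Faber expansion $q=\sum q_nP_n$ on $\{G<4\eta\}$ with $|q_n|\lesssim e^{-4n\eta}$. We define
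$$p=\sum_{n\leq d/2}q_nP_n+\vartheta P_d.$$
This polynomial has degree $d$, and the bounds on $P_n$ show that
\begin{equation}\label{eq:faber}
p-q-Q\ \text{ is negligible on }\{G\leq3\eta\},\qquad |p-Q|\lesssim d^2e^{dG/2}\ \text{ on }\C.
\end{equation}

\begin{prop}\label{prop:p}
For small $r$, the polynomial $p$ has the following properties.
\begin{enumerate}[(a)]
\item $|p(x)|\geq10(1+|x|)$ on $\{G\geq3\eta\}$, and in particular outside $U_b$.
\item Near $E$, $p-q$ coincides with a function $\mathcal E$ on $\C$ whose supremum and Lipschitz constant are negligible.
\item If $x\notin E_1$ and $p(x)\in D_1$, then $G(x)\sim\eta$ and $|p'(x)|\gtrsim1/(r\ell(x))$.
\item If $y\notin E_1$ and $\dist(p(y),\cC)=o(1)$, then $\dist(y,F_+\cup F_-)\geq r^4$.
\end{enumerate}
\end{prop}

\begin{proof}
On $\{G\geq3\eta\}$ we have $|Q|\geq e^{2dG/3}$, so $|p|\geq\frac12e^{2dG/3}$ by \eqref{eq:faber}. Since $dG\gtrsim r^{-2}$ and $e^G\geq|x|/2$, this gives (a). On $\{G\leq\eta/2\}$, $p-q$ is negligible. This set contains the $c\eta^2$-neighborhood of $E$, so Cauchy's estimate and a cut-off function give (b).

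In case (c), $G(x)<3\eta$ by (a), and $q(x)\notin D_2$. So $r\lesssim|Q(x)|\lesssim1$, which yields $G(x)=\eta+O(|\log r|/d)\sim\eta$. Use $\log\Phi$ as a coordinate near $x$. The function $p-Q$ is bounded on a disk of radius $\eta/2$, so its derivative is $O(1/\eta)$. The derivative of $Q$ has modulus $d\,|Q|\gtrsim1/(r\eta)$. By Koebe's theorem, $|\Phi'/\Phi|\asymp\eta/\dist(x,E)$. Finally $\dist(x,E)\lesssim\ell(x)$, because $E$ contains $v-bY_\pm$ by Proposition \ref{prop:gb}(b). This proves (c).

Suppose that (d) fails along a sequence $r\to0$. By (c), $G(y)\sim\eta$. Outside any fixed neighborhood of $\xi_\pm$, points within $r^4$ of the fingers either lie in $E$ or satisfy $G\gtrsim1$. So we may assume that $y\to\xi_+$, say. Put $t=z(y)/z(\xi_+)$, with $z$ as in \eqref{eq:notch}. Then $|\arg t|\leq\pi/(2N)+o(1)$, and $t$ lies within $O(r^3)$ of the double sector
$$S=\{|\arg(\pm(t-1))|\leq\psi\}.$$
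By \eqref{eq:notch} and $G(y)\sim\eta$, $t$ is bounded and $\re t^N\to1$. On the right half of $S$, $\re t^N$ increases along the rays from $1$, since $N\psi=1/10$. On the part of the left half inside the notch, $|t|<1$ unless $t=1$. Hence $t\to1$, and \eqref{eq:notch} gives
$$\log\frac{Q(y)}{Q(\xi_+)}=Nd\eta\,(t-1)(1+o(1)).$$
As $d\eta r^3\to0$, this number lies within $o(1)$ of the double sector of half-angle $2\psi$ about $\R$. On the other hand, by \eqref{eq:faber}, $Q(y)=x-g(\xi_+)+o(1)$ for some $x\in\cC$, and $1<|x-g(\xi_+)|<7$. So the real part of the logarithm is at most $2$ in absolute value, and its imaginary part is at most $2\tan2\psi+o(1)$ in absolute value. This contradicts \eqref{eq:arg}.
\end{proof}

\section{Hyperbolicity}\label{sec:hyp}

From now on $f(x,y)=(p(x)-by,x)$, and $r$ is small.

\begin{lem}\label{lem:critical}
Every bounded orbit satisfies $x_n\in U_b$, $p(x_n)\in D_1$ and $\dist(x_n,\cC)\geq b^{3/4}$ for all $n$.
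\end{lem}

\begin{proof}
Let $m=\sup|x_n|$, so that $|p(x_n)|\leq2m$. By Proposition \ref{prop:p}(a), either $x_n\in U_b$ or $|x_n|\leq m/5$. Hence $m\leq2$. Then $|p(x_n)|\leq4$, so every $x_n$ lies in $U_b$. By \eqref{eq:orbit}, $p(x_n)\in D_1$.

Suppose that $\dist(x_0,\cC)<b^{3/4}$ along a sequence $r\to0$. Then $p(x_0)=v+O(b^{3/2})$, so
$$x_1=v-b\xi,\qquad \xi=x_{-1}+O(b^{1/2}).$$
Since $x_1\in U_b$, we have $\xi\in F_+\cup F_-$. Moreover $b^{1/2}=o(r^4)$ and $p(x_{-1})=x_0+O(b)$. So Proposition \ref{prop:p}(d) forces $x_{-1}\in E_1$. Along a subsequence, $x_{-1}$ therefore converges to a point $y\in g\inv(\cC)$, say $y\in Y_+$.

Observe that if $g_b(x_j)$ lies in $D$ at distance $\gg r$ from $\fr D$, then $x_j\in E_1$ and $x_{j+1}=g_b(x_j)+O(r)$. By Proposition \ref{prop:gb}(b) this applies to $j=1$. With \eqref{eq:phase} we obtain
$$x_2\sim s_+\Xi_+(y)=\lambda^{-n}z,$$
where $z\in Z$ is fixed, $n\to\infty$ and $r\lambda^n\to0$. Apply the observation inductively in the Koenigs coordinate. For $0\leq j\leq n$ we get
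$$\chi\inv(x_{2+j})=\lambda^j\chi\inv(x_2)+O(r\lambda^j)=\lambda^{j-n}(z+o(1)).$$
The induction continues because these points are nearly real and of size $\gg r$. So $x_{2+n}\to\chi(z)$. By \eqref{eq:Z}, $x_{2+n+n_0}$ converges to a point of $W$. This is impossible, since it belongs to $U_b$.
\end{proof}

\begin{prop}\label{prop:hyp}
The map $f$ is hyperbolic, $K=J$, and $f$ has no attracting cycle.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:cone} with $\rho_b$ and the constant $(1+\Lambda)/2$. The second condition holds because $b\rho_b(x_1)/\rho_b(x_{-1})\lesssim b^{1-\alpha}$. If $x_0\notin E_1$, the first one follows from Proposition \ref{prop:p}(c). If $x_0\in E_1$, then $x_1\approx g_b(x_0)$ and $p'(x_0)-(1+r)g_b'(x_0)$ is negligible. The first condition then follows from Lemmas \ref{lem:expansion} and \ref{lem:critical}.
\end{proof}

\section{A path in the Julia set}\label{sec:path}

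\begin{prop}\label{prop:path}
There is a bounded non-constant continuous function $x:\R\to\C$ such that
\begin{equation}\label{eq:functional}
p(x(\tau))=x(4\tau)+b\,x(\tau/4).
\end{equation}
\end{prop}

We obtain $x$ as the fixed point of a lifting operator.

\subsection{Lifting through the critical points}
Put $\gamma_b=\iota_b\circ\iota\inv\circ\gamma$ and $h_{m,b}=\iota_b\circ t_m$. Then $\gamma_b=\gamma+O(b)$ and $g_b(\gamma_b(\tau))=\gamma(4\tau)$. For a function $x$ on $\R$ let $\|x\|=\sup_\tau\rho_b(\gamma(\tau))|x(\tau)|$. The set
$$\cX=\{x:\R\to\overline D\ \text{ continuous},\ \|x-\gamma_b\|\leq r^{3/4}\}$$
is convex and complete. Its elements satisfy $|x-\gamma_b|\lesssim r^{1/4}\ell(\gamma)$.

For $x\in\cX$ define
$$z(\tau)=A\inv\big(x(4\tau)+b\,x(\tau/4)-\mathcal E(x(\tau))\big)\in A\inv(D_1)\subset D.$$
We have
\begin{equation}\label{eq:z}
|z(\tau)-\gamma(4\tau)|\lesssim(\|x-\gamma_b\|+r)\,\ell(\gamma(4\tau))^\alpha+b,
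\end{equation}
and in particular $z(\tau)\approx\gamma(4\tau)$. We want to lift $z$ by $g_b$ to a curve close to $\gamma_b$.

Fix a large constant $R$, and for $m\in\Z$ let $I'_m=\{|\tau-\tau_m|^\sigma\leq Rb\}$. By Lemma \ref{lem:loop}, $|\gamma(4\tau)-v|$ is $\lesssim Rb$ on these intervals and $\gtrsim Rb$ outside their interiors, with constants independent of $R$. On $\overline U$ we have $\dist(\cdot,[w,\infty))\gtrsim|\cdot-v|$. So by \eqref{eq:z}, outside the interiors of the $I'_m$ the segment $[\gamma(4\tau),z(\tau)]$ avoids $[w,\infty)$ and $\dd(v,b)$. There we set
$$\cT x(\tau)=h_{m,b}(z(\tau))\qquad\text{for }\tau\in I_m.$$
The next lemma is the reason for the choice of the fingers.

\begin{lem}\label{lem:winding}
On $I'_m$ we have $|z-v|\asymp b$, and the analytic continuation of $h_{m,b}$ along $z|_{I'_m}$ is $h_{m+1,b}$.
\end{lem}

\begin{proof}
Suppose that $m$ is even; for odd $m$, use the other finger and the lower half-plane. Then $4\tau_m\equiv1/4$, so $y=\gamma(\tau_m/4)$ belongs to $Y_+$. On $I'_m$,
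\begin{equation}\label{eq:past}
z(\tau)-v=\gamma_b(4\tau)-(v-by)+o(b).
\end{equation}
By Proposition \ref{prop:gb}(b), $g_b$ maps a disk $\dd(v-by,cb)$ to points of modulus $\asymp s_+$ and of argument smaller than $\theta$ in absolute value. By Lemma \ref{lem:loop}, $\gamma$ avoids such points. So $\gamma_b$ avoids the disk, and $|z-v|\asymp b$.

The arc $\gamma(16I'_m)$ joins two conjugate points of $D$, of modulus $\asymp(Rb)^\nu\gg s_+$, and meets the real axis only at $0$. Close it up by a vertical segment $S$. By Lemma \ref{lem:loop}(b), the resulting loop has winding number $\pm1$ about $g_b(v-by)$. The branch $h_{2,b}$ is injective on the convex set $\overline D\cap\dd(0,w)$. Hence the loop $\gamma_b(4I'_m)\cup h_{2,b}(S)$ has winding number $\pm1$ about $v-by$. The arc $h_{2,b}(S)$ lies within $O(b)$ of $h_2(S)$, so its height above the real axis is $\asymp Rb$. For large $R$ it stays above $v-by$.

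By \eqref{eq:past}, the path $z|_{I'_m}$, closed up in the upper half-plane, thus winds once around $v$. Continuation along it exchanges the two branches which have the same value at $v_+$. By \eqref{eq:match}, these are $h_{m,b}$ and $h_{m+1,b}$.
\end{proof}

Therefore $\cT x$ extends across the intervals $I'_m$ to a continuous curve in $g_b\inv(D)\subset D$, with $g_b(\cT x)=z$ and $\dist(\cT x,\cC)\gtrsim\sqrt b$.

\subsection{The fixed point}
\begin{proof}[Proof of Proposition \ref{prop:path}]
We claim that
\begin{equation}\label{eq:T}
|\cT x(\tau)-\gamma_b(\tau)|\lesssim(\|x-\gamma_b\|+r)\,\ell(\gamma(\tau))^{1-2\nu}.
\end{equation}
On $I'_m$, both points are within $O(\sqrt b)$ of $\gamma(\tau_m)\in\cC$, and the claim is clear. Elsewhere they are the images under $h=h_{m,b}$ of the endpoints of the segment $[\gamma(4\tau),z(\tau)]$. Along this segment, Proposition \ref{prop:gb}(a) and (c) give
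$$|h'|\lesssim\ell(\gamma(4\tau))^{-1/2}\,\ell(h)^{1-2\nu}.$$
By \eqref{eq:z}, the length of the segment times $\ell(\gamma(4\tau))^{-1/2}$ is $O(\|x-\gamma_b\|+r)$. So $\ell(h)^{2\nu}$ varies by $O(r^{3/4})=o(b^{2\nu})$. Thus $\ell(h)\asymp\ell(\gamma(\tau))$ on the whole segment, and \eqref{eq:T} follows by integration.

In particular $\cT x(\tau)\approx\gamma(\tau)$. By Lemma \ref{lem:expansion}, uniformly in $x$ and $\tau$,
$$|g_b'(\cT x(\tau))|\,\rho_b(\gamma(4\tau))\geq(\Lambda-o(1))\,\rho_b(\gamma(\tau)).$$
If $z,z'$ correspond to $x,x'\in\cX$, then
$$\rho_b(\gamma(4\tau))\,|z(\tau)-z'(\tau)|\leq(1+O(b^{1-\alpha}))\,\|x-x'\|.$$
The lifts vary continuously along the segment from $x$ to $x'$ in $\cX$. So these two inequalities give $\|\cT x-\cT x'\|\leq(\Lambda\inv+o(1))\|x-x'\|$. By \eqref{eq:T}, $\|\cT\gamma_b-\gamma_b\|=O(r)=o(r^{3/4})$. Hence $\cT$ maps $\cX$ into itself and has a fixed point $x$.

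For this fixed point, $q(x(\tau))=A(z(\tau))\in D_1$, so $x(\tau)\in E_1$. There $p=q+\mathcal E$, and \eqref{eq:functional} follows. Finally $x$ is not constant, since $x(0)\to0$ and $x(1/4)\to v$ as $r\to0$.
\end{proof}

\begin{proof}[Proof of part (B) of the Main Theorem]
By Proposition \ref{prop:hyp}, $f$ is hyperbolic and has no attracting cycle. It is dissipative, so its Julia set is disconnected by the theorem of \cite{connex} quoted in the introduction. By \eqref{eq:functional}, $(x(4^n\tau))_{n\in\Z}$ is a bounded orbit for every $\tau$. So $\tau\mapsto(x(\tau),x(\tau/4))$ is a non-constant path in $K=J$. By \eqref{eq:degree}, $b\sim d^{-k/(2k+16)}$. It remains to take $k$ large and then $r$ small.
\end{proof}

\subsection{Concluding remarks}
The exponent $1/2$ in (B) comes from Lemma \ref{lem:green}: the Green function loses a factor of about $b$ on each side of the opening between the fingers. Two questions remain open. We do not know whether Conjecture \ref{conj} becomes true for $|\jac f|<d^{-C}$, with $C=1$ or with some larger absolute constant. We also do not know whether stable slices are always totally disconnected when $d^{-\kappa}\leq|\jac f|<1$ (see \cite[Question 4.4]{DL}).

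\begin{thebibliography}{99}

\bibitem{bs1} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of $\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103 (1991), 69--99.

\bibitem{BeS} D. Beliaev and S. Smirnov, \emph{On Littlewood's constants}, Bull. London Math. Soc. 37 (2005), 719--726.

\bibitem{BL} C. J. Bishop and K. Lazebnik, \emph{A geometric approach to polynomial and rational approximation}, arXiv:2301.02888.

\bibitem{connex} R. Dujardin, \emph{Some remarks on the connectivity of Julia sets for 2-dimensional diffeomorphisms}, in: Complex dynamics, Contemp. Math. 396, Amer. Math. Soc., 2006; arXiv:math/0412162.

\bibitem{DL} R. Dujardin and M. Lyubich, \emph{Structure of hyperbolic polynomial automorphisms of $\C^2$ with disconnected Julia sets}, arXiv:2309.14135.

\bibitem{eremenko} A. Eremenko, \emph{Lower estimate in Littlewood's conjecture on the mean spherical derivative of a polynomial and iteration theory}, Proc. Amer. Math. Soc. 112 (1991), 713--715.

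\bibitem{ishii} Y. Ishii, \emph{Hyperbolic polynomial diffeomorphisms of $\C^2$. I: A non-planar map}, Adv. Math. 218 (2008), 417--464.

\bibitem{IS} Y. Ishii and J. Smillie, \emph{Homotopy shadowing}, Amer. J. Math. 132 (2010), 987--1029.

\bibitem{LW} J. L. Lewis and J.-M. Wu, \emph{On conjectures of Arakelyan and Littlewood}, J. Analyse Math. 50 (1988), 259--283.

\bibitem{pommerenke} Ch. Pommerenke, \emph{Boundary behaviour of conformal maps}, Springer, 1992.

\bibitem{wolf} C. Wolf, \emph{Dimension of Julia sets of polynomial automorphisms of $\C^2$}, Michigan Math. J. 47 (2000), 585--600.

\end{thebibliography}

\end{document}
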